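\documentclass{amsart}
\usepackage{amssymb,amsmath,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[]{Soliton resolution in $L^2$ for the mass-critical NLS slightly above the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution at the critical regularity for the focusing, mass-critical NLS with mass slightly above that of the ground state. A non-scattering solution converges in $L^2$, along all times, to the sum of one modulated ground state and one free wave. This is shown for even solutions in one dimension, and for solutions without any symmetry in three dimensions. The second result uses the Merle--Rapha\"el spectral property, whose published proof is numerically assisted.
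\end{abstract}
\maketitle

\section{Introduction}
We study the focusing, mass-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+\Delta u+F(u)=0,\qquad F(u)=|u|^{4/d}u,\qquad u(0)=u_0\in L^2(\R^d).
\end{equation}
Set $p=2+\frac4d$. By \cite{CW}, \eqref{nls} has a unique maximal solution on an interval $(T^-,T^+)$ that is continuous in $L^2$ and lies in $L^p_{t,x}$ locally in time. Its $L^2$ norm is constant.

\begin{definition}[Scattering]
The solution $u$ scatters forward if $\|u\|_{L^p([0,T^+)\times\R^d)}<\infty$. Equivalently, $T^+=\infty$ and $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$.
\end{definition}

Scaling, phase rotation, translation and Galilean boosts act on $L^2$ through the unitary maps
\begin{equation}\label{group}
gf(x)=e^{i\gamma}e^{i\xi\cdot(x-x_0)}\lambda^{-d/2}f\Big(\frac{x-x_0}\lambda\Big),\qquad g=(\lambda,\gamma,x_0,\xi).
\end{equation}
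Let $Q$ be the ground state, the positive radial decaying solution of $\Delta Q+F(Q)=Q$. The soliton $e^{it}Q$ does not scatter, and its pseudoconformal transform blows up in finite time. Up to the mass of $Q$ nothing else can happen.

\begin{theorem}[Dodson \cite{D15,D1,Dd}]\label{tD}
Solutions with $\|u_0\|_2<\|Q\|_2$ scatter. If $d\le15$, $\|u_0\|_2=\|Q\|_2$ and $u$ does not scatter forward, then up to symmetries $u$ is the soliton or its pseudoconformal transform. The latter scatters backward.
\end{theorem}

Now suppose that for a small $\alpha>0$,
\begin{equation}\label{mass}
\|u_0\|_2\le\|Q\|_2+\alpha.
\end{equation}
For $H^1$ solutions that blow up in finite time, Merle and Rapha\"el \cite{MR1,MR2,MR3,MR4} proved that $u(t)$ splits into a concentrating copy of $Q$ and a remainder that converges in $L^2$. Their analysis depends on conservation of energy. For $L^2$ data the following is known. It is due to Fan \cite{Fan} for symmetric solutions, and to Dodson in general, first for $d=1$ \cite{Dseq1} and then for $d\ge2$ \cite{Dseqd}.

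\begin{theorem}\label{tseq}
If \eqref{mass} holds and $u$ does not scatter forward, then there are $t_n\nearrow T^+$ and $g_n$ of the form \eqref{group} with $g_n^{-1}u(t_n)\rightharpoonup Q$ in $L^2$.
\end{theorem}

More recently, and for arbitrary mass, Kwak and Kwon \cite{KK} excluded self-similar blowup in $L^2$. For radial finite time blowup in $d\geq2$ they also obtained a log-log bound and convergence outside parabolic regions. The mass of finite energy blowup solutions was shown in \cite{MD} to concentrate at finitely many points. These works do not identify the profile of the singular part.

Theorem \ref{tseq} leaves open what happens between the times $t_n$, and what becomes of the mass not carried by $Q$. The soliton resolution conjecture predicts the answer to both questions. We prove it in two settings.

\begin{theorem}\label{t1}
Let $d=1$. There is $\alpha>0$ such that the following holds. If $u_0\in L^2$ is even, satisfies \eqref{mass}, and $u$ does not scatter forward, then there are $u_+\in L^2$ and $g(t)=(\lambda(t),\gamma(t),0,0)$ such that
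\begin{equation}\label{res}
\lim_{t\nearrow T^+}\|u(t)-g(t)Q-e^{it\Delta}u_+\|_{L^2}=0,\qquad \|u_0\|_2^2=\|Q\|_2^2+\|u_+\|_2^2 .
\end{equation}
Moreover, as $t\nearrow T^+$, $g(t)^{-1}u(t)\to Q$ weakly in $L^2$ and strongly in $L^2_{loc}$. Also $\lambda(t)^2=o(T^+-t)$ if $T^+<\infty$, and $\lambda(t)^2=o(t)$ if $T^+=\infty$.
\end{theorem}

In three dimensions no symmetry is needed, but we use the spectral property on which the Merle--Rapha\"el theory rests. Let $\Lambda=\frac d2+y\cdot\nabla$ and $\langle f,h\rangle=\int f\bar h$.

\begin{definition}[Spectral property, $d=3$]
If $\eps=\eps_1+i\eps_2\in H^1$, with $\eps_1$ orthogonal to $Q,\Lambda Q,y_jQ$ and $\eps_2$ orthogonal to $\Lambda Q,\Lambda^2Q,\partial_jQ$, then
\begin{equation}\label{SP}
B(\eps):=\int|\nabla\eps|^2+\int Q^{1/3}(y\cdot\nabla Q)\Big(\frac{14}9\eps_1^2+\frac23\eps_2^2\Big)\gtrsim\int|\nabla\eps|^2+e^{-|y|}|\eps|^2 .
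\end{equation}
\end{definition}

A numerically assisted proof of this property is given in \cite{FMR}; see also \cite{YRZ}.

\begin{theorem}\label{t3}
Let $d=3$ and assume the spectral property. There is $\alpha>0$ such that every $L^2$ solution that satisfies \eqref{mass} and does not scatter forward obeys the conclusions of Theorem \ref{t1}, with $g(t)$ of the general form \eqref{group}.
\end{theorem}

\begin{remark}
No regularity or decay of $u_0$ is assumed, and finite and infinite $T^+$ are treated together. The proof needs local decay of free waves at the rate $t^{-3/2}$. This is where evenness is used when $d=1$, and it is the reason for omitting $d=2$. We make no claim in the remaining cases, or for large mass.
\end{remark}

We describe the difficulty. Near $Q$, the excess mass $\beta$ of the core drives its scale through $b_s+b^2\approx\beta$, where $b\approx-\lambda_s/\lambda$ and $ds=\lambda^{-2}dt$. If $\beta>0$, the core becomes self-similar and exchanges mass with the radiation at a rate exponentially small in $\beta^{-1/2}$. In $H^1$ the energy limits the number of times the core can turn around. In $L^2$ it might collapse and shed mass, then expand and take the same mass back, infinitely often. The main new step is to prove that the waves attached to the collapsing and to the expanding phases are almost orthogonal, even after scattering off the core. This gives a spacetime bound for the radiation (Theorem \ref{tbound}).

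Several ingredients are borrowed. Truncated self-similar profiles and the exponentially small flux go back to Perelman \cite{P} and Merle--Rapha\"el \cite{MR3}. Lemma \ref{lFGR} is a Fermi golden rule in the spirit of \cite{SW}. Estimates for linearized flows with slowly varying parameters were developed by Beceanu \cite{B}. For the use of \eqref{SP} to exclude eigenvalues, see \cite{MS}.

From now on either $d=1$, $u$ is even and $x_0=\xi=0$, or $d=3$ and the spectral property holds.

\section{A preliminary reduction}
Let $\mathcal M$ be the set of all $gQ$.

\begin{theorem}\label{tcond}
There is $\delta_0>0$ such that the conclusions of Theorems \ref{t1} and \ref{t3} hold for every solution that does not scatter forward and satisfies $\dist_{L^2}(u(t),\mathcal M)\le\delta_0$ for $0\le t<T^+$.
\end{theorem}

\begin{proof}[Proof that Theorem \ref{tcond} implies Theorems \ref{t1} and \ref{t3}]
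It is enough to show that for small $\alpha$, $\dist(u(t),\mathcal M)\le\delta_0$ for all $t$ near $T^+$. Otherwise there are non-scattering solutions $u_n$ with $\|u_n\|_2\to\|Q\|_2$, and times $t_n$, such that $\|u_n\|_{L^p([0,t_n]\times\R^d)}\ge n$ and $\dist(u_n(t_n),\mathcal M)>\delta_0$.

By Theorem \ref{tD}, $\|Q\|_2^2$ is the critical mass for scattering. Hence by \cite[Proposition 2.1]{TVZ}, a subsequence of $u_n(t_n)$ converges in $L^2$ modulo the full group \eqref{group}. By the stability theory in \cite{TVZ}, the limit generates a solution that scatters in neither direction. By Theorem \ref{tD} it is a soliton, so $u_n(t_n)=g_nQ+o(1)$. When $d=1$, evenness forces $x_{0,n}/\lambda_n\to0$ and $\lambda_n\xi_n\to0$. In both cases $\dist(u_n(t_n),\mathcal M)\to0$, a contradiction.
\end{proof}

\section{Decomposition of the solution near $Q$}
When $d=1$, let $k=1$ and let $\sigma$ be a smooth odd function with $|\sigma|\le1$ and $\sigma(y)=1$ for $y\ge1$. When $d=3$, let $k=0$ and $\sigma\equiv1$. Call a function \emph{admissible} if $d=3$, or if $d=1$ and it is odd. Put
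\[
\|f\|_Y=\|\jy^{-20}f\|_{H^{k/2}},\qquad \|f\|_{Y^*}=\|\jy^{20}f\|_{H^{-k/2}}.
\]
The operator $g^{-1}e^{i\tau\Delta}g'$ has the kernel
\begin{equation}\label{kernel}
\Big(\frac{\lambda\lambda'}{4\pi i\tau}\Big)^{d/2}\exp i\Big(\frac{|x_0+\lambda y-x_0'-\lambda'y'|^2}{4\tau}-\lambda\xi\cdot y+\lambda'\xi'\cdot y'-\gamma+\gamma'\Big).
\end{equation}
When $d=1$, its odd part contains the factor $\sin(\lambda\lambda'yy'/2\tau)$. So in both dimensions, if $|\tau|\gtrsim\max(\lambda,\lambda')^2$ and $f$ is admissible,
\begin{equation}\label{decay}
\|\jy^{-3}g^{-1}e^{i\tau\Delta}g'f\|_{H^k}\lesssim(\lambda\lambda'/|\tau|)^{3/2}\|\jy^3f\|_{H^{-k}}.
\end{equation}

\subsection{The linearized operator}
Let $L_+=-\Delta+1-(1+\frac4d)Q^{4/d}$, $L_-=-\Delta+1-Q^{4/d}$, and
\[
\cL\eps=i(\Delta\eps-\eps+F'(Q)\eps)=L_-\eps_2-iL_+\eps_1 .
\]
Let $\rho$ be the radial solution of $L_+\rho=|y|^2Q/4$. By \cite{W}, the spectrum of $\cL$ is purely imaginary, and its generalized kernel $\mathcal N$ is the real span of $iQ$, $\Lambda Q$, $i|y|^2Q$, $\rho$, $\partial_jQ$, $iy_jQ$. When $d=1$ we work with even functions and drop the last two. Let $\Pi$ be the projection onto $\mathcal N$ along its orthogonal complement for the form $\operatorname{Im}\langle\cdot,\cdot\rangle$. It commutes with $\cL$.

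\begin{lemma}\label{lspec}
For $\tau\ge0$, $\|\jy^{-3}e^{\tau(\cL-\Pi)}\jy^{-3}\|_{L^2\to L^2}\lesssim\langle\tau\rangle^{-3/2}$.
\end{lemma}
\begin{proof}
On $\mathcal N$ the flow decays exponentially, so consider $e^{\tau\cL}(1-\Pi)$. For $d=1$, \cite[Theorem 2.1]{KS} states that this operator is uniformly bounded on $L^2$ and maps $\jy^{-1}L^1$ to $\jy L^\infty$ with norm $O(\tau^{-3/2})$. For $d=3$, \cite[Theorems 1 and 2]{ES} give the $L^2$ bound and an $L^1\to L^\infty$ bound $O(\tau^{-3/2})$, provided $\cL$ has no nonzero eigenvalue and no resonance at $\pm i$.

An eigenvalue or resonance would give a nonzero solution $\eps=e^{i\mu\tau}f_1+e^{-i\mu\tau}f_2$ of $\eps_\tau=\cL\eps$, with $\mu\in\R\setminus\{0\}$ and $\nabla f_j,\jy^{-1}f_j\in L^2$. The function $\Pi\eps$ is a polynomial in $\tau$ and is periodic with mean zero, so it vanishes. Choose real $c_1(\tau),c_2(\tau)$ so that $\tilde\eps=\eps+c_1\Lambda Q+ic_2Q$ satisfies $\langle\tilde\eps_1,\Lambda Q\rangle=\langle\tilde\eps_2,\Lambda^2Q\rangle=0$. This is possible since $\langle Q,\Lambda^2Q\rangle=-\|\Lambda Q\|_2^2$. Then $\tilde\eps$ satisfies all the orthogonality conditions for \eqref{SP}, and
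\[
\tilde\eps_\tau=\cL\tilde\eps+c_1'\Lambda Q+i(c_2'-2c_1)Q .
\]
The last two terms do not contribute to the virial identity, which reads $\frac d{d\tau}\langle\tilde\eps_2,\Lambda\tilde\eps_1\rangle=-B(\tilde\eps)$. To justify it, replace $\Lambda$ by its antisymmetric truncation at radius $R$. The error is $O(\int_{|y|\ge R}|\nabla\tilde\eps|^2+|y|^{-2}|\tilde\eps|^2)+o(1)$, which tends to zero. Integrating over a period gives $\int B(\tilde\eps)\,d\tau=0$. Since \eqref{SP} extends to $\dot H^1$ by density, $\tilde\eps=0$. Thus $\eps\in\mathcal N$ and $\eps=0$.
\end{proof}

\subsection{The profiles}
Whenever $\beta>0$ we write $\nu=\sqrt\beta$.

\begin{lemma}\label{lprof}
For small $|\beta|$ there are real radial functions $P_\beta$ such that
\[
\Psi_\beta:=\Delta P_\beta-P_\beta+\tfrac\beta4|y|^2P_\beta+F(P_\beta)
\]
and $P_\beta$ have the following properties.
\begin{enumerate}
\item The map $\beta\mapsto e^{|y|/10}P_\beta\in H^2$ is $C^1$, $P_0=Q$ and $\partial_\beta P_\beta|_{\beta=0}=\rho$. If $\beta\le0$ then $\Psi_\beta=0$.
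\item If $\beta>0$, then $\Psi_\beta$ is supported in $R-1\le|y|\le R:=2\sqrt{1-\beta}/\nu$, and there is $\kappa=\kappa(\beta)$ with
\begin{equation}\label{kappa}
e^{-3/\nu}\le\kappa\le e^{-1/(5\nu)},\qquad\|\Psi_\beta\|_{H^2}\lesssim\kappa,\qquad|\partial_\beta\kappa|+\|\partial_\beta\Psi_\beta\|_2\lesssim\nu^{-4}\kappa .
\end{equation}
\item If $j''=(1-\beta y^2/4)j$, $j(0)=0$ and $j(R)=1$, then $\int_0^\infty y^{\frac{d-1}2}\Psi_\beta\,j\,dy\gtrsim\nu\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $W_\beta=\beta|y|^2/4$ if $\beta\le0$, and
\[
W_\beta=\min\{\beta|y|^2/4,\ 1-\beta,\ (3-\nu|y|)_+\}\qquad\text{if }\beta>0.
\]
In the second case $W_\beta=\beta|y|^2/4$ for $|y|\le R$. Always $|\partial_\beta W_\beta|\lesssim\jy^2$.

Let $\phi$ be radial with $\phi(0)=0$ and $\phi'=\frac14$, except that $\phi'=0$ on $1.8<\nu|y|<2.2$ when $\beta>0$. Then $|y|/5\le\phi\le|y|/4$ and $1-W_\beta-|\nabla\phi|^2\gtrsim\jy^{-2}$. Put $\mathcal R_\beta=(-\Delta+1-W_\beta)^{-1}$. Pairing the equation for $v=\mathcal R_\beta f$ with $e^{2\vartheta\phi}v$ gives
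\[
\|\jy^{-1}e^{\vartheta\phi}v\|_2\lesssim\|\jy e^{\vartheta\phi}f\|_2,\qquad0\le\vartheta\le1 .
\]
By elliptic regularity, $\mathcal R_\beta$ maps $e^{-c|y|}L^2$ to $e^{-c'|y|}H^2$, uniformly in $\beta$, when $0<c'<4c/5$ and $c\le1/4$. By the resolvent identity and dominated convergence, $\mathcal R_\beta$ is a $C^1$ function of $\beta$ as an operator from $e^{-|y|/4}L^2$ to $e^{-|y|/9}H^2$.

Since $L_+$ is injective on radial functions, the implicit function theorem gives a $C^1$ family of solutions of $\tilde P=\mathcal R_\beta(|\tilde P|^{1+4/d})$ in $e^{-|y|/9}H^2$, equal to $Q$ at $\beta=0$. They are positive by the maximum principle. Let $P_\beta=\tilde P$ for $\beta\le0$. For $\beta>0$ let $P_\beta=\chi\tilde P$, where $\chi$ is a translate by $R$ of a fixed smooth function of $|y|$ that decreases from $1$ at $R-1$ to $0$ at $R$. This proves (1).

Let $\beta>0$. The function $q=y^{\frac{d-1}2}\tilde P$ solves $q''=(1-W_\beta-\tilde P^{4/d})q$ on $y>0$. For a fixed large $y_0$, the coefficient lies in $(0,1)$ when $y\ge y_0$, because $1-W_\beta\ge\frac34$ for $y\le1/\nu$ and $1-W_\beta\geq\beta$ everywhere. Hence $0<-q'<q$ for $y\ge y_0$, and similarly $-q'\ge q/2$ for $y\ge3/\nu$. Set $\kappa=q(R)$. Since
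\[
y^{\frac{d-1}2}\Psi_\beta=\chi''q+2\chi'q'+(\chi^{1+4/d}-\chi)\tilde P^{4/d}q,
\]
the first two parts of \eqref{kappa} follow. Next, $l=\partial_\beta q/q$ satisfies
\[
(q^2l')'=-\big(\partial_\beta W_\beta+\tfrac4d\tilde P^{4/d-1}\partial_\beta\tilde P\big)q^2=O(y^2q^2).
\]
Integrating from infinity gives $|l'|\lesssim\nu^{-3}$ on $[y_0,R]$, and so $|l|\lesssim\nu^{-4}$ there. As $|\partial_\beta R|\lesssim\nu^{-3}$, this proves (2).

Finally, $j$ is convex on $[0,R]$ and $1/y\le j'/j\le\coth y$. Therefore
\[
\int(\chi''q+2\chi'q')j=\int|\chi'|(|q'|j+qj')\gtrsim\nu\kappa .
\]
The remaining term of $\Psi_\beta$ contributes $O(e^{-c/\nu}\kappa)$.
\end{proof}

For $\beta>0$ let $\cH=-\Delta+1-\beta|y|^2/4$, which is essentially self-adjoint on $C_c^\infty$. For either sign $\iota=\pm1$, the lens transform gives
\begin{equation}\label{lens}
e^{-i\tau\cH}=e^{i\iota\nu|y|^2/4}\,g_\tau^{-1}e^{it_\tau\Delta}\,e^{-i\iota\nu|y|^2/4},\qquad g_\tau=(e^{-\iota\nu\tau},\tau,0,0),\qquad t_\tau=\frac{1-e^{-2\iota\nu\tau}}{2\iota\nu}.
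\end{equation}
Using \eqref{decay} for $|\tau|\ge1$, and conservation of the $H^k$ norm by $e^{it\Delta}$ for $|\tau|\le1$,
\begin{equation}\label{Hdecay}
\|\jy^{-4}e^{-i\tau\cH}\sigma\Psi_\beta\|_{H^k}\lesssim\nu^{-3}\kappa\,e^{-\nu|\tau|}.
\end{equation}
Define the \emph{emission rate} $\omega(\beta)=\int_\R\langle e^{-i\tau\cH}\sigma\Psi_\beta,\sigma\Psi_\beta\rangle\,d\tau$. For $\beta\le0$ set $\omega=0$.

\begin{lemma}\label{lFGR}
For $\beta>0$, $\ell>0$ and $\iota=\pm1$,
\begin{gather}
\Big\|\int_0^\ell e^{i\tau\cH}\sigma\Psi_\beta\,d\tau\Big\|_2^2=\ell\omega+O(\nu^{-9}\kappa^2),\qquad\nu^4\kappa^2\lesssim\omega\lesssim\nu^{-8}\kappa^2,\label{FGR}\\
\Big\|e^{-i\iota\nu|y|^2/4}\int_0^\infty e^{\mp i\tau\cH}\sigma\Psi_\beta\,d\tau\Big\|_Y\lesssim\nu^{10}\kappa.\label{forbid}
\end{gather}
\end{lemma}
\begin{proof}
The identity and the upper bound in \eqref{FGR} follow from \eqref{Hdecay}. Multiplication by $y^{\frac{d-1}2}$ identifies odd functions ($d=1$) or radial functions ($d=3$) with functions on $(0,\infty)$. Then $\cH$ becomes $-\partial_y^2+1-\beta y^2/4$ with the Dirichlet condition, and $\cH j=0$.

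On $[0,R+2]$, both $j$ and $j'$ are $O(1)$. For $y\ge R+2$ put $n^2=\beta y^2/4-1\gtrsim\nu$. The quantity $j^2+j'^2/n^2$ is nonincreasing, hence $O(\nu^{-1})$. For $y\ge4/\nu$, the substitution $z=n^{1/2}j$, $d\zeta=n\,dy$ gives $z_{\zeta\zeta}+z=Vz$ with $\int|V|\,d\zeta\lesssim1$. Altogether $j^2\lesssim\nu^{-2}\jy^{-1}$ and $j'^2\lesssim\nu^{-2}\jy$. So for $\ell\geq1$ the function $j_\ell=\jy^{-1/\ell}j$ satisfies
\[
\ell^{-1}\|j_\ell\|_2+\|\cH j_\ell\|_2\lesssim\nu^{-1}\ell^{-1/2}.
\]
Let $h_\ell$ be the integral in \eqref{FGR}. Then $\ell\,\sigma\Psi_\beta=h_\ell-i\cH\int_0^\ell h_\tau\,d\tau$, so
\[
|\langle\sigma\Psi_\beta,j_\ell\rangle|\lesssim\nu^{-1}\ell^{-1/2}\sup_{\tau\le\ell}\|h_\tau\|_2 .
\]
Letting $\ell\to\infty$ and using Lemma \ref{lprof}(3) gives $\nu\kappa\lesssim\nu^{-1}\omega^{1/2}$.

Let $v$ be the integral in \eqref{forbid}. By \eqref{Hdecay}, $\|\jy^{-4}v\|_{H^k}\lesssim\nu^{-4}\kappa$, which gives \eqref{forbid} in the region $|y|\ge1/(4\nu)$. Also $\cH v=\mp i\sigma\Psi_\beta$, so $v$ is a multiple of $j$ on $(0,1/\nu)$. There $j'/j\ge\sqrt3/2$. Hence $v$ is $O(e^{-c/\nu}\kappa)$ in $H^k(|y|\le1/(2\nu))$.
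\end{proof}

\subsection{Modulation}
Suppose $\dist(u(t),\mathcal M)\le\delta$ on a time interval starting at $0$, with $\delta$ small. By the implicit function theorem there are absolutely continuous parameters $g=(\lambda,\gamma,x_0,\xi)$, $b$, $\beta$ such that
\begin{equation}\label{dec}
u=g(U+\eps),\qquad U=e^{-ib|y|^2/4}P_\beta,\qquad\Pi\eps=0,\qquad\|\eps\|_2+|b|+|\beta|\lesssim\delta .
\end{equation}
We use the time $s=\int_0^t\lambda^{-2}$. Let $m=(m_1,\dots,m_6)$, where
\begin{gather*}
m_1=\frac{\lambda_s}\lambda+b,\qquad m_2=\gamma_s-\xi\cdot\partial_sx_0+\lambda^2|\xi|^2-1,\qquad m_3=b_s+b^2-\beta,\\
m_4=\beta_s,\qquad m_5=\frac{\partial_sx_0}\lambda-2\lambda\xi,\qquad m_6=\lambda\xi_s .
\end{gather*}
A function $gw$ solves the free equation exactly when $w_s=\cA w$, where
\[
\cA=i(\Delta-1)+(m_1-b)\Lambda-im_2+m_5\cdot\nabla-im_6\cdot y .
\]
The propagator of $\cA$ is $\cU(s,s')=g(s)^{-1}e^{i(t-t')\Delta}g(s')$, with $t=t(s)$ and $t'=t(s')$. Substituting \eqref{dec} into \eqref{nls},
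\begin{equation}\label{eps}
\eps_s=\cA\eps+i\big(F(U+\eps)-F(U)\big)+m\cdot\Xi+\theta,\qquad\theta=ie^{-ib|y|^2/4}\Psi_\beta,
\end{equation}
where
\[
m\cdot\Xi=ie^{-ib|y|^2/4}\Big[-im_1\Lambda-m_2+(m_3-2bm_1)\frac{|y|^2}4+im_4\partial_\beta-im_5\cdot\Big(\nabla-\frac{iby}2\Big)-m_6\cdot y\Big]P_\beta .
\]
The components of $\Xi$ are bounded in $Y^*\cap L^{p'}$, and at $b=\beta=0$ they form a basis of $\mathcal N$. Theorem \ref{tcond} will follow from the next estimate.

\begin{theorem}\label{tbound}
Let $\delta$ be small and let \eqref{dec} hold for $s\in[0,S]$. Put $a(s)=\|\eps(s)\|_Y$, $A=\|a\|_{L^2(0,S)}$ and $\Gamma=\int_0^S\omega(\beta(s))\,ds$. Then, uniformly in $S$,
\[
A+\Gamma^{1/2}+\|\eps\|_{L^p([0,S]\times\R^d)}\lesssim\delta .
\]
\end{theorem}

The next three sections contain its proof. By continuity in $S$ we may assume $\|\eps\|_{L^p_{s,y}}\le\delta^{1/2}$. Put $Z=\delta+A+\Gamma^{1/2}$, which is finite by local smoothing. The notation $o(\cdot)$ refers to the limit $\delta\to0$, uniformly in $u$ and $S$. Note that $\nu\lesssim\delta^{1/2}$.

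\section{A local decay estimate}
The remainder $F(U+\eps)-F(U)-F'(Q)\eps$ is bounded by a multiple of $\delta e^{-c|y|}|\eps|+|U|^{4/d-1}|\eps|^2+|\eps|^{1+4/d}$. By Young's inequality it equals $N_1+N_2$, with
\[
|N_1|\lesssim\delta^{1/2}e^{-c|y|}|\eps|,\qquad|N_2|\lesssim\delta^{1/2-2/d}|\eps|^{1+4/d}.
\]
Thus $r(s)=\|N_2(s)\|_{p'}$ satisfies $\|r\|_{L^{p'}(0,S)}\lesssim\delta$. Apply $\Pi$ to \eqref{eps}. Since $\Pi\eps=\Pi\cL\eps=0$ and $\|\Pi\theta\|_2\lesssim e^{-c/\nu}\kappa$,
\begin{equation}\label{mod}
|m|\lesssim\delta^{1/2}\|\jy^{-20}\eps\|_2+\delta\,\omega^{1/2}+r,\qquad\text{and so}\qquad\int_s^{s+1}|m|\lesssim\delta .
\end{equation}
With $\cV=iF'(Q)-\Pi$, equation \eqref{eps} becomes
\begin{equation}\label{eps2}
\eps_s=\cA\eps+\cV\eps+f+G+\theta,\qquad\|f\|_{Y^*}\lesssim\delta^{1/2}(a+\omega^{1/2}),\qquad\|G\|_{p'}\lesssim r .
\end{equation}
For $d=1$ we have $[\sigma,\cA]\eps=-i\sigma''\eps-2i\sigma'\eps_y-(m_1-b)y\sigma'\eps$. So in both dimensions, for any measurable $E\subset[0,S]$,
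\begin{equation}\label{weq}
\begin{gathered}
(\sigma\eps)_s=\cA\sigma\eps+h+\tilde G+1_E\sigma\theta,\\
\|h\|_{Y^*}\lesssim a+\delta^{1/2}\omega^{1/2}+1_{E^c}\|\theta\|_{Y^*},\qquad\|\tilde G\|_{p'}\lesssim r .
\end{gathered}
\end{equation}

By \eqref{mod}, $\lambda$ changes by a bounded factor on intervals of length $1/\delta$. Hence, with $\lambda=\lambda(s)$ and $\lambda'=\lambda(s')$,
\begin{equation}\label{slow}
|t-t'|\gtrsim\min(|s-s'|,1/\delta)\max(\lambda,\lambda')^2\qquad\text{if }|s-s'|\ge1 .
\end{equation}
Define
\[
D(s,s')=\frac{|t-t'+i(\lambda^2+\lambda'^2)|}{2\lambda\lambda'}.
\]
This is the hyperbolic cosine of half the distance between $t+i\lambda^2$ and $t'+i\lambda'^2$ in the hyperbolic plane. Therefore $D(s,s'')\le2D(s,s')D(s',s'')$. Also $D\gtrsim\min(|s-s'|,1/\delta)$, and $D\lesssim1+|s-s'|$ when $|s-s'|\le1/\delta$. If $D(s,s')\le K$, then
\begin{equation}\label{ball}
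(2K)^{-1}\le\lambda'/\lambda\le2K,\qquad|t-t'|\le4K^2\lambda^2 .
\end{equation}
So for fixed $s$ the set of such $s'$ has measure $O(K^4)$.

\begin{lemma}\label{lfree}
The kernel $D^{-5/4}$ defines a bounded operator on $L^2(ds)$. For admissible functions,
\begin{equation}\label{Udecay}
\|\cU(s,s')v\|_Y\lesssim D(s,s')^{-3/2}\|v\|_{Y^*}\qquad\text{if }|s-s'|\ge1,
\end{equation}
and solutions of $w_s=\cA w+h+G$ satisfy
\begin{equation}\label{free}
\|w\|_{L^\infty L^2\cap L^p_{s,y}\cap L^2Y}\lesssim\|w(0)\|_2+\|h\|_{L^2Y^*}+\|G\|_{L^{p'}_{s,y}} .
\end{equation}
On intervals of bounded length, \eqref{free} holds for all functions.
\end{lemma}
\begin{proof}
By \eqref{slow}, $\lambda'\lesssim|t-t'|^{1/2}$ when $|s-s'|\ge1$. Hence
\[
\int_{|s-s'|\ge1}D^{-5/4}\lambda'\,ds'\lesssim\lambda^{5/4}\int_{|t-t'|\gtrsim\lambda^2}|t-t'|^{-9/8}\,dt'\lesssim\lambda,
\]
and Schur's test applies. Estimate \eqref{Udecay} follows from \eqref{decay} and \eqref{slow}.

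On bounded intervals, \eqref{free} is the usual combination of Strichartz and local smoothing estimates \cite{KPV}. Summing over unit intervals and using \eqref{Udecay} off the diagonal, the retarded and advanced Duhamel operators map $L^2Y^*$ to $L^2Y$. By $TT^*$, $\|\cU(s,0)v\|_{L^2Y}\lesssim\|v\|_2$. The remaining bounds follow from the Strichartz estimates, duality and the Christ--Kiselev lemma \cite{CK}, since $p'<2<p$.
\end{proof}

\begin{lemma}\label{lfrozen}
Let $z_\tau=(\cL-\Pi)z+f+G+\Theta$ on $[0,\tau_1]$, where $\sigma^2\Theta=\Theta$ and all functions are even if $d=1$. Let $w_\tau=i(\Delta-1)w+\sigma\Theta$ with $w(0)=\sigma z(0)$. Then, uniformly in $\tau_1$,
\[
\|z\|_{L^2Y}\lesssim\|w\|_{L^2Y}+\|(1-\sigma^2)z(0)\|_2+\|f\|_{L^2Y^*}+\|G\|_{L^{p'}_{\tau,y}} .
\]
\end{lemma}
\begin{proof}
Let $M$ denote the right side. Define $\tilde w$ like $w$, with the additional source $\sigma G$. By \eqref{free} in a fixed frame, $\|\tilde w\|_{L^2Y}\lesssim M$. The function $z_1=z-\sigma\tilde w$ has initial value $(1-\sigma^2)z(0)$ and solves
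\[
\partial_\tau z_1=(\cL-\Pi)z_1+f_1+(1-\sigma^2)G,\qquad\|f_1\|_{L^2Y^*}\lesssim M .
\]
If $d=3$, Lemma \ref{lspec} and Young's inequality finish the proof.

Let $d=1$. At frequencies above $1$, \eqref{free} holds globally for $i(\Delta-1)$ without a parity condition, by \cite{KPV} and \cite{CK}. Let $z_2$ solve this free equation with data $P_{>1}z_1(0)$ and source $P_{>1}(f_1+(1-\sigma^2)G)$. Then $\|z_2\|_{L^2Y}\lesssim M$. The difference $z_3=z_1-z_2$ solves the equation for $\cL-\Pi$, with data in $\jy^{-20}L^2$ and source in $(L^2_\tau+L^{6/5}_\tau)\jy^{-20}L^2$, both of size $O(M)$. By Lemma \ref{lspec}, $\|\jy^{-20}z_3\|_{L^2L^2}\lesssim M$. This controls $P_{\le1}z_3$ in $L^2Y$. Finally, $P_{>1}z_3$ solves the free equation with source $P_{>1}(\cV z_3+\dots)$, and the smoothing estimate applies again.
\end{proof}

The next theorem says that the core is excited only at times when a wave reaches it. Let $L=\delta^{-1/4}$, and let $\Sigma^L$ be the $L$-neighborhood in $[0,S]$ of a set $\Sigma$. Put
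\[
w^+(s)=\int_{E\cap[0,s]}\cU(s,s')\sigma\theta(s')\,ds',\qquad w^-(s)=\int_{E\cap[s,S]}\cU(s,s')\sigma\theta(s')\,ds' .
\]

\begin{theorem}\label{tloc}
Suppose $\|1_{E^c}\theta\|_{L^2Y^*}=o(Z)$. For every measurable $\Sigma\subset[0,S]$ and either sign,
\[
\|a\|_{L^2(\Sigma)}\lesssim\|w^\pm\|_{L^2(\Sigma^L;Y)}+\delta+o(Z).
\]
\end{theorem}
\begin{proof}
The map $u\mapsto\bar u(-t)$ preserves \eqref{dec}, so it suffices to treat $w^+$. Split $[0,S]$ at the points of $s_*+L\mathbb Z$, where $s_*\in[0,L)$ will be chosen later. Let $J$ be one of the resulting intervals and $s_0$ its left endpoint. Using the symmetries, assume $t(s_0)=0$ and that $g(s_0)$ is the identity.

By \eqref{mod}, on $J$ the parameters of $\tilde g=e^{-it}g(s)$ are within $O(\delta L^2)=o(1)$ of those of the identity. Hence $\lambda^{-2}\tilde g\cV\tilde g^{-1}-\cV$ has norm $o(1)$ from $Y$ to $Y^*$. By \eqref{eps2}, Lemma \ref{lfrozen} applies to $z=\tilde g\eps$ in the time $t$, with $\Theta=\lambda^{-2}\tilde g1_E\theta$. By \eqref{weq}, the function $w$ of that lemma is $\tilde g$ applied to
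\[
w^{in}(s)+\int_0^{s_0}\cU(s,s')h\,ds'-\int_{s_0}^s\cU(s,s')\tilde G\,ds',
\]
where $w^{in}=w^++\cU(s,0)\sigma\eps(0)+\int_0^s\cU(s,s')\tilde G\,ds'$. By \eqref{free}, $\|w^{in}-w^+\|_{L^2Y}\lesssim\delta$.

Split the integral of $h$ at $s_0-L^{1/2}$. Use \eqref{free} on the recent part, and \eqref{Udecay} with $D\gtrsim L^{1/2}$ on the rest. This gives
\begin{align*}
\|a\|_{L^2(J)}\lesssim{}&\|w^{in}\|_{L^2(J;Y)}+\|r\|_{L^{p'}(J)}+\|f+1_{E^c}\theta\|_{L^2(J;Y^*)}+o(1)\|a\|_{L^2(J)}\\
&+L^{-1/8}\Big\|\int D^{-5/4}\|h(s')\|_{Y^*}\,ds'\Big\|_{L^2(J)}+\|h\|_{L^2([s_0-L^{1/2},s_0];Y^*)}+\|(1-\sigma^2)\eps(s_0)\|_2 .
\end{align*}
Square and sum over the intervals that meet $\Sigma$. Recall that $\|h\|_{L^2Y^*}\lesssim Z$ and $p'<2$. The last term is $O(\delta)$ if $s_0=0$, and $O(a(s_0))$ otherwise. Apart from $s_0=0$, the sum of the squares of the last two terms has mean $O(L^{-1/2}Z^2)$ over $s_*\in[0,L)$. Choose $s_*$ where it does not exceed its mean.
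\end{proof}

\section{Self-similar intervals}
We now choose the set $E$. Let $K=K(\nu)=\exp(\nu^{-1/2})$. A quantity is \emph{negligible} if it is $O(\nu^N)$ for every $N$. A set of times is \emph{thin} if the integral of $\nu^{-40}\kappa^21_{\beta>0}$ over it is $o(Z^2)$. On a thin set, both $\|\theta\|_{Y^*}^2$ and $\omega$ have integral $o(Z^2)$.

We will twice use the following \emph{density criterion}. Suppose that each point of a set is the center of a subinterval of $[0,S]$ on which $\nu$ and $\kappa$ vary by a bounded factor, and in which the set has density $O(\nu^{100})$. Then the set is thin. Indeed, these intervals contain a cover with bounded overlap, so the integral is $O(\int\nu^{60}\kappa^2\,ds)$, which is $o(\Gamma)$ by \eqref{FGR}.

\begin{definition}
A dyadic interval $I$ with center $s_I$ is self-similar if $\beta(s_I)=\nu^2>0$, $\nu^{-100}\le|I|\le4\nu^{-100}$, the interval $I^*=[s_I-\nu^{-300},s_I+\nu^{-300}]$ lies in $[0,S]$, and for some $\iota=\pm1$,
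\[
\sup_{I^*}|b-\iota\nu|+\int_{I^*}|m|\,ds\le K^{-1/4}.
\]
A cell is a maximal self-similar interval. It is collapsing if $\iota=1$ and expanding if $\iota=-1$.
\end{definition}

Cells have disjoint interiors. We write $\nu_I,\kappa_I,\omega_I,K_I,\lambda_I,\theta_I$ for values at $s_I$. The \emph{bottom} of $I^*$ is the endpoint $s_I^\flat=s_I+\iota\nu_I^{-300}$, the \emph{top} is the other endpoint, and $T_I=t(s_I^\flat)$.

\begin{lemma}\label{lcells}
The set of times that lie in no cell is thin.
\end{lemma}
\begin{proof}
Call a time $s$ with $\beta(s)=\nu^2>0$ \emph{quiet} if $J_s=[s-\nu^{-400},s+\nu^{-400}]\subset[0,S]$ and $\int_{J_s}(a+r)\le K^{-1}$. Since $\int a^2+r^{p'}\lesssim1+A^2$, the non-quiet times with $\sqrt\beta\in[\nu,2\nu]$ have measure $O(\nu^{-400}K^3(1+A^2))$. Sum over dyadic $\nu\lesssim\delta^{1/2}$ and use \eqref{kappa}. The non-quiet times contribute $o(\delta^2)(1+A^2)$, so they form a thin set.

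Let $s$ be quiet. By \eqref{mod}, \eqref{kappa} and a continuity argument for $\beta$, $\int_{J_s}|m|\lesssim K^{-1}$. So $\nu$ and $\kappa$ are constant on $J_s$ up to a factor $1+o(1)$, and
\[
b'+b^2=\nu^2+e\quad\text{on }J_s,\qquad\int_{J_s}|e|\le K^{-1/2}.
\]
Let $b_+$ solve this equation with value $\nu$ at the left endpoint of $J_s$. Let $b_-$ solve it with value $-\nu$ at the right endpoint. These are the stable directions, so $|b_\pm\mp\nu|\lesssim K^{-1/2}$ on $J_s$.

Either $b\equiv b_-$, or $\varrho=(b-b_+)/(b-b_-)$ solves $\varrho'=-(b_+-b_-)\varrho$. Hence, outside one interval of length at most $\nu^{-2}$, we have $|\varrho|\ge K$ or $|\varrho|\le K^{-1}$. It follows that $b=-\nu+O(K^{-1/2})$ before that interval and $b=\nu+O(K^{-1/2})$ after it. Every point of the middle half of $J_s$ at distance at least $2\nu^{-300}$ from that interval lies in a self-similar interval. The density criterion applies.
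\end{proof}

Put $\psi(s)=e^{-it\Delta}g(s)\sigma\theta(s)$ and $\mathcal D_\lambda f=\lambda^{-d/2}f(\cdot/\lambda)$. By a \emph{phase space translation} we mean a map \eqref{group} with $\lambda=1$.

\begin{lemma}\label{lmodel}
Let $I$ be a cell, $\nu=\nu_I$, and $\ell_I(s)=\lambda_Ie^{-\iota\nu(s-s_I)}$. On $I^*$, the ratios $\lambda/\ell_I$, $\beta/\nu^2$, $\kappa/\kappa_I$ and $\omega/\omega_I$ differ negligibly from $1$. There is a phase space translation $\mathcal T_I$ such that for $s,s'$ within $\nu^{-200}$ of $s_I$,
\begin{align}
e^{iT_I\Delta}\psi(s)&\approx\mathcal T_Ik_I(s),\qquad k_I(s):=e^{i(s-s_I)}\mathcal D_{\ell_I(s)}\varphi_I,\qquad\varphi_I:=e^{i\iota\Delta/(2\nu)}\sigma\theta_I,\label{modelA}\\
\cU(s,s')\sigma\theta(s')&\approx ie^{-i\iota\nu|y|^2/4}e^{-i(s-s')\cH}\sigma\Psi_{\nu^2}.\label{modelB}
\end{align}
The errors are negligible multiples of $\kappa_I$, in $L^2$ for \eqref{modelA} and in $Y$ for \eqref{modelB}.
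\end{lemma}
\begin{proof}
The statements on $\lambda,\beta,\kappa$ follow from the definition of a cell and \eqref{kappa}. Likewise $\|\theta(s)-\theta_I\|_2/\kappa_I$ is negligible, and $\|\theta(s)\|_{H^2}\lesssim\kappa_I$.

Apply a boost and a translation to $u$ so that $\xi=0$ at the top of $I^*$ and $x_0=0$ at the bottom. This does not change $\cU$, and it changes $e^{iT_I\Delta}\psi$ by a phase space translation. Integrating $m_6$ from the top, $\lambda|\xi|$ is negligible on $I^*$. Integrating $m_5$ from the bottom, so is $|x_0|/\lambda$. In each case the ratio of scales under the integral is at most $2$. Then $\gamma(s)-\gamma(s_I)-(s-s_I)$ is negligible. For $|s-s_I|\le\nu^{-200}$, so is $(T_I-t)/\lambda^2-\iota/(2\nu)$.

This proves \eqref{modelA}. It also shows that the parameters of $\cU(s,s')$ differ negligibly from those in \eqref{lens}. For $|s-s'|\ge1$, \eqref{modelB} follows by comparing the kernels \eqref{kernel}. For $|s-s'|\le1$ it holds in $L^2$, and we interpolate with the $H^1$ bound.

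The same comparison holds with any value of $\beta$ on $I^*$ in place of $\nu^2$. By \eqref{Hdecay}, only $|\tau|\le\nu^{-2}$ matters in the definition of $\omega$. Since $\omega\gtrsim\nu^4\kappa^2$, the statement on $\omega$ follows.
\end{proof}

Write $D(s,I)$ and $D(I,J)$ for the infima of $D$ over the cells. Constants below may be large, but they are absolute.

\begin{lemma}\label{lnear}
Let $I$ be a cell, $\nu=\nu_I$, and $D(s,I)\le K_I^{30}$. Then
\begin{equation}\label{near}
|\log(\lambda(s)/\lambda_I)|\lesssim\nu^{-99},\qquad|t(s)-t(s_I)|\le\lambda_I^2e^{C\nu^{-99}}.
\end{equation}
Moreover, either $\dist(s,I)\le\nu^{-2}$, or $s$ lies outside $I^*$ on the side of its bottom.
\end{lemma}
\begin{proof}
The bounds \eqref{near} follow from \eqref{ball}. Let $s'\in I$ and $|s-s'|>\nu^{-2}$. If $s\in I^*$, the two scales differ by a factor $\gtrsim e^{1/\nu}$. If $s$ lies beyond the top, then $|t-t'|\gtrsim\lambda(s')^2e^{2/\nu}$, while $\lambda(s)^2\lesssim|t-t'|$ by \eqref{slow}. In both cases $D(s,s')\gtrsim e^{1/\nu}\gg K_I^{30}$.
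\end{proof}

Two distinct cells are \emph{neighbors} if $D(I,J)\le\max(K_I,K_J)^3$. A cell $I$ is \emph{dominated} if it has a neighbor with $\nu_J\ge100\nu_I$.

Let $I,J$ be undominated neighbors. Then $\nu_I\sim\nu_J$ and $D(I,J)\le\min(K_I,K_J)^{30}$. Applying Lemma \ref{lnear} to both cells leaves two possibilities.
\begin{enumerate}
\item They are \emph{adjacent}: $\dist(I,J)\le\nu_I^{-2}$. Then they have the same sign.
\item They are \emph{facing}: the earlier one is collapsing and the later one is expanding.
\end{enumerate}
An undominated cell $I$ has $O(1)$ undominated neighbors. For adjacent ones this is clear. If two facing ones were more than $C'\nu_I^{-100}$ apart, with $C'$ large, then by Lemma \ref{lmodel} the time $t$ elapsed between them would violate \eqref{near}.

A facing pair, with $I$ collapsing, is \emph{matched} if
\begin{equation}\label{match}
|T_I-T_J|\le\lambda_I^2\exp(-\nu_I^{-100}).
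\end{equation}
Call a cell \emph{good} if it is undominated and, in case it is collapsing, it is matched with every undominated cell facing it. Let $E$ be the union of the good cells.

\begin{lemma}\label{lgood}
The complement of $E$ is thin.
\end{lemma}
\begin{proof}
Fix a cell $J$. By the measure bound after \eqref{ball}, $J$ dominates $O(|J|K(\nu)^{12})$ cells $I$ with $\nu_I\in[\nu,2\nu]$. By \eqref{kappa}, all the cells dominated by $J$ together contribute $O(|J|e^{-30/\nu_J})=o(|J|\omega_J)$. So the dominated cells form a thin set.

Next let $I_1,I_2$ be undominated collapsing cells that are not good, and put $\nu=\nu_{I_1}$. We claim that
\[
\nu^{-101}\le s_{I_2}-s_{I_1}\le\nu^{-299}
\]
is impossible. Given this, the density criterion applies with intervals of length $\nu^{-299}/2$, and Lemma \ref{lcells} completes the proof.

Suppose these inequalities hold. Let $J_1,J_2$ be undominated cells facing $I_1,I_2$ respectively, and let $O=[s_{I_2},s_{J_2}]$. By \eqref{near} and Lemma \ref{lmodel},
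\begin{equation}\label{short}
t(s_{J_2})-t(s_{I_2})\le\lambda_{I_2}^2e^{C\nu^{-99}}\le\lambda_{I_1}^2\exp(-\nu^{-100}).
\end{equation}
The point $s_{I_1}^\flat$ lies in $O$, because $I_1^*$ contains $s_{I_2}$ and, as $b>0$ on $I_1^*$, does not contain $s_{J_2}$.

By \eqref{slow} and \eqref{short}, $\lambda^2\lesssim\lambda_{I_1}^2\exp(-\nu^{-100})$ on $O$. So by \eqref{near}, $s_{J_1}\notin O$. Since $s_{J_1}>s_{I_1}^\flat$, we get $s_{J_1}>s_{J_2}$. Again by \eqref{near},
\[
t(s_{J_1})-t(s_{J_2})\le\lambda_{I_1}^2e^{C\nu^{-99}}\le\lambda_{J_2}^2e^{C\nu^{-298}}.
\]
As $\lambda$ grows exponentially on $J_2^*$, this forces $s_{J_1}-s_{J_2}\lesssim\nu^{-299}$. Thus $J_1^*$ contains $s_{J_2}$. It does not contain $s_{I_2}$, so $s_{J_1}^\flat\in O$. By \eqref{short}, $I_1$ and $J_1$ are matched. Since $J_1$ was arbitrary, $I_1$ is good, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{tbound}}
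In this section all cells are good. Put
\[
h_I=\int_I\psi(s)\,ds,\qquad\mu_I=|I|\omega_I\gtrsim\nu_I^{-96}\kappa_I^2 .
\]
Let $H_+$ and $\Gamma_+$ be the sums of $h_I$ and of $\mu_I$ over the collapsing cells. Let $H_-$ and $\Gamma_-$ be the sums over the expanding cells. By Lemmas \ref{lmodel} and \ref{lgood},
\begin{equation}\label{Gsum}
\Gamma=\Gamma_++\Gamma_-+o(Z^2).
\end{equation}

\begin{lemma}\label{lgram}
For any coefficients $c_I$, $\|\sum c_Ih_I\|_2^2=(1+o(1))\sum|c_I|^2\mu_I$. Also, for $s_1<s_2$,
\begin{equation}\label{var}
\Big\|\int_{E\cap[s_1,s_2]}\psi\,ds\Big\|_2^3\lesssim\Gamma^{1/2}\int_{s_1}^{s_2}\omega\,ds .
\end{equation}
\end{lemma}
\begin{proof}
We have $\langle\psi(s'),\psi(s)\rangle=\langle\cU(s,s')\sigma\theta(s'),\sigma\theta(s)\rangle$. By \eqref{modelB} and \eqref{FGR}, for every interval $I'\subset I$,
\begin{equation}\label{diag}
\Big\|\int_{I'}\psi\,ds\Big\|_2^2=|I'|\omega_I+O(\nu_I^{-9}\kappa_I^2).
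\end{equation}
In particular $\|h_I\|_2^2=(1+o(1))\mu_I$. If $I\neq J$ are not neighbors, \eqref{Udecay} gives
\[
|\langle h_I,h_J\rangle|\le o(1)\int_I\int_JD^{-5/4}\omega_I^{1/2}\omega_J^{1/2}\,ds\,ds',
\]
because $D^{-1/4}$ absorbs all powers of $\nu_I^{-1}$ and $\nu_J^{-1}$. By Lemma \ref{lfree} these pairs contribute $o(1)\sum|c_I|^2\mu_I$. Each cell has $O(1)$ neighbors, so it remains to prove
\begin{equation}\label{pair}
|\langle h_I,h_J\rangle|=o(\mu_I^{1/2}\mu_J^{1/2})\qquad\text{for neighbors }I,J.
\end{equation}
For adjacent cells, \eqref{modelB} and \eqref{Hdecay} give the bound $O(\nu_I^{-9}\kappa_I^2)$, which suffices.

Now let $I$ be collapsing and let $J$ face it. Write $\nu=\nu_I$ and $K=K_I$. The norms of $\varphi_I/\kappa_I$ and $\varphi_J/\kappa_J$ in $H^2\cap\jy^{-2}L^2\subset L^1\cap L^\infty$ are $O(\nu^{-C})$. By \eqref{match} and \eqref{near}, $|T_I-T_J|/\ell_J^2$ is negligible on $J$. So \eqref{modelA} holds for $J$ with $T_I$ in place of $T_J$, after changing $\mathcal T_J$. Up to a negligible multiple of $\kappa_I\kappa_J$,
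\[
\langle h_I,h_J\rangle=\Big\langle\int_Ik_I\,ds,\ \mathcal T\int_Jk_J\,ds'\Big\rangle,
\]
where $\mathcal T$ is a phase space translation, by $(x_*,\xi_*)$ say. Split $J$ according to the size of $\varpi(s')=\max(|x_*|/\ell_J(s'),|\xi_*|\ell_J(s'))$.

Where $\varpi\ge K^3$, the product $\langle k_I(s),\mathcal Tk_J(s')\rangle$ is a negligible multiple of $\kappa_I\kappa_J$ for every $s$. Indeed, either $\ell_I(s)$ and $\ell_J(s')$ differ by a factor $K$, or the two functions are separated in space or in frequency by $K^2$ times their width.

The set where $K^{-1}<\varpi<K^3$ has measure $O(\nu^{-3/2})$. It contributes $O(\nu^{-3/2}\kappa_J\mu_I^{1/2})$.

The set $J'$ where $\varpi\le K^{-1}$ is an interval. On it, $\mathcal T$ acts on $k_J$ as a constant phase, up to a negligible error. Let $\mathsf A=-i\Lambda$, which is self-adjoint. Since $\mathcal D_\lambda=e^{-i(\log\lambda)\mathsf A}$,
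\[
k_I(s)=e^{i(s-s_I)(1+\nu_I\mathsf A)}\mathcal D_{\lambda_I}\varphi_I,\qquad k_J(s')=e^{i(s'-s_J)(1-\nu_J\mathsf A)}\mathcal D_{\lambda_J}\varphi_J .
\]
Integrating the exponentials,
\[
\Big\|1_{\mathsf A\ge0}\int_Ik_I\Big\|_2\lesssim\kappa_I,\qquad\Big\|1_{\mathsf A<0}\int_{J'}k_J\Big\|_2\lesssim\kappa_J .
\]
So the two waves lie essentially on opposite halves of the spectrum of $\mathsf A$. By \eqref{diag}, $J'$ contributes $O(\kappa_I\mu_J^{1/2}+\kappa_J\mu_I^{1/2})$. This proves \eqref{pair}.

For \eqref{var}, the cells contained in $[s_1,s_2]$ are handled by the first claim. At most two partial cells $I'\subset I$ remain. For these, $\|\int_{I'}\psi\|_2^3\lesssim\mu_I^{1/2}|I'|\omega_I$. This follows from \eqref{diag} if $|I'|\ge1$, and from $\|\psi\|_2\lesssim\kappa_I$ otherwise.
\end{proof}

We next find the times at which these waves reach the core. The \emph{shadow} of $I$ is
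\[
\Sigma_I=\{s:\ D(s,I)\le K_I,\ \dist(s,I)>\nu_I^{-2}\}.
\]
By Lemma \ref{lnear}, it lies after $I^*$ if $I$ is collapsing and before $I^*$ if $I$ is expanding. Let $\Sigma_+$ and $\Sigma_-$ be the unions of the shadows of the collapsing and of the expanding cells. Put $v_\pm(s)=g(s)^{-1}e^{it\Delta}H_\pm$. By \eqref{free} and Lemma \ref{lgram}, $\|v_\pm\|_{L^2Y}\lesssim\Gamma^{1/2}$.

\begin{lemma}\label{lshadow}
We have $\Sigma_+^L\cap\Sigma_-=\Sigma_-^L\cap\Sigma_+=\emptyset$, and
\[
\|w^\pm-v_\pm\|_{L^2Y}+\|v_\pm\|_{L^2(\Sigma_\pm^c;Y)}=o(\Gamma^{1/2}).
\]
\end{lemma}
\begin{proof}
Let $w_I^\pm$ be the contribution of $I$ to $w^\pm$, so that $w_I^++w_I^-=g^{-1}e^{it\Delta}h_I$. We claim that
\begin{equation}\label{offshadow}
\Big\|\sum_I1_{\Sigma_I^c}(s)\|w_I^\pm(s)\|_Y\Big\|_{L^2(0,S)}=o(\Gamma^{1/2}).
\end{equation}
If $D(s,I)>K_I$, then \eqref{Udecay} gives $\|w_I^\pm(s)\|_Y\le o(1)\int_ID^{-5/4}\omega^{1/2}\,ds'$. These terms are summed by Lemma \ref{lfree}.

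The remaining sets $\{\dist(s,I)\le\nu_I^{-2}\}$ have bounded overlap. On them $\|w_I^\pm\|_Y\lesssim\nu_I^{-4}\kappa_I$, by \eqref{modelB} and \eqref{Hdecay}. If $s\in I$ is at distance at least $\nu_I^{-2}$ from the endpoints, the integral in \eqref{modelB} may be extended to a half-line with negligible error. Then \eqref{forbid} gives $\|w_I^\pm\|_Y\lesssim\nu_I^{10}\kappa_I$. So the integral of $\|w_I^\pm\|_Y^2$ over this set is $O(\nu_I^{-10}\kappa_I^2+|I|\nu_I^{20}\kappa_I^2)=o(\mu_I)$. This proves \eqref{offshadow}.

On $\Sigma_I$ we have $w_I^-=0$ if $I$ is collapsing, and $w_I^+=0$ if $I$ is expanding. The second assertion of the lemma now follows from \eqref{offshadow}.

For the first, suppose $s\in\Sigma_I$, $s'\in\Sigma_J$ and $|s-s'|\le L$, with $I$ collapsing and $J$ expanding. Then $D(I,J)\lesssim LK_IK_J$, and $L\ll K_I$. So $I$ and $J$ are neighbors, hence facing and matched. We have $s>s_I^\flat$ and $s'<s_J^\flat$. By \eqref{near},
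\[
\lambda(s')\sim\lambda(s)\ge\lambda_Ie^{-C\nu_I^{-99}}\gg\lambda(s_I^\flat).
\]
Since $\lambda$ changes by a bounded factor on intervals of length $2L$, we get $s-s_I^\flat>2L$, and so $s'-s_I^\flat>L$. By \eqref{slow},
\[
T_J-T_I\ge t(s')-t(s_I^\flat)\gtrsim\lambda(s')^2\ge\lambda_I^2e^{-C\nu_I^{-99}}.
\]
This contradicts \eqref{match}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tbound}]
By Lemma \ref{lgood}, Theorem \ref{tloc} applies. Use it with $\Sigma=[0,S]$, then with $w^+$ and $\Sigma=\Sigma_-$, and then with $w^-$ and $\Sigma=\Sigma_+$. By Lemma \ref{lshadow},
\begin{equation}\label{three}
A\lesssim\Gamma^{1/2}+\delta+o(Z),\qquad\|a\|_{L^2(\Sigma_\pm)}\lesssim\delta+o(Z).
\end{equation}
Let $X(s)=e^{-it\Delta}g(s)\sigma\eps(s)$, so that $\|X(s)\|_2\lesssim\delta$. By \eqref{weq},
\begin{equation}\label{duh}
X(S)-X(0)=H_++H_-+\int_0^Se^{-it\Delta}g(s)(h+\tilde G)\,ds .
\end{equation}
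Pair this with $H_\pm$. By Lemma \ref{lgram}, $\|H_\pm\|_2^2=(1+o(1))\Gamma_\pm$ and $\langle H_+,H_-\rangle=o(\Gamma)$. By the Strichartz estimate, the term with $\tilde G$ is $O(\delta\Gamma^{1/2})$. By \eqref{weq}, Lemma \ref{lshadow} and \eqref{three},
\[
\int_0^S\|h\|_{Y^*}\|v_\pm\|_Y\,ds\lesssim\|h\|_{L^2(\Sigma_\pm;Y^*)}\Gamma^{1/2}+o(Z^2)\lesssim\delta\Gamma^{1/2}+o(Z^2).
\]
Therefore $\Gamma_\pm\lesssim\delta\Gamma^{1/2}+o(Z^2)$. Together with \eqref{Gsum} and \eqref{three}, this gives $Z^2\lesssim\delta Z+o(Z^2)$. So $Z\lesssim\delta$.

It remains to bound $\eps$ in $L^p$. By \eqref{var}, the path $s\mapsto e^{-it\Delta}g(s)w^+(s)$ has $3$-variation $O(\Gamma^{1/2})$ in $L^2$. Since $3<p$, the embedding $V^3\subset U^p$ of \cite{HHK} and the Strichartz estimate give $\|w^+\|_{L^p_{s,y}}\lesssim\Gamma^{1/2}$. By \eqref{weq} and \eqref{free}, $\|\sigma\eps\|_{L^p_{s,y}}\lesssim\delta$. This is all that is needed when $d=3$.

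When $d=1$, multiply \eqref{eps2} by $\jy^{-40}$ and apply \eqref{free} on an interval $J$ of unit length. Start from a time at which $a\le\|a\|_{L^2(J)}$. Since $\|\jy^{-40}\theta\|_{Y^*}\lesssim\omega^{1/2}$,
\begin{equation}\label{local}
\|\jy^{-40}\eps\|_{L^\infty L^2\cap L^6_{s,y}(J)}\lesssim\|a+\omega^{1/2}\|_{L^2(J)}+\|r\|_{L^{6/5}(J)}.
\end{equation}
If $S<1$, start from $s=0$ instead, which adds $O(\delta)$. Summing over $J$ gives $\|(1-\sigma^2)\eps\|_{L^6_{s,y}}\lesssim\delta$. Thus $\|\eps\|_{L^p_{s,y}}\lesssim\delta\ll\delta^{1/2}$, which closes the continuity argument.
\end{proof}

\section{Proof of Theorem \ref{tcond}}
Take $\delta=\delta_0$ small. By Theorem \ref{tbound}, $\|u\|_{L^p([0,t(s)]\times\R^d)}^p\lesssim s+1$. Since $u$ does not scatter, $s\to\infty$ as $t\nearrow T^+$. So
\[
a\in L^2(0,\infty),\qquad\omega\in L^1(0,\infty),\qquad r\in L^{p'}(0,\infty).
\]

\emph{The parameters.} By \eqref{mod}, $\int_s^{s+1}|m|\to0$. Hence any sequence of translates $(b,\beta)(s_n+\cdot)$ with $s_n\to\infty$ has a subsequence that converges locally uniformly to a bounded solution on $\R$ of
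\[
b'=\beta-b^2,\qquad\beta'=0 .
\]
A limit with $\beta>0$ is excluded by $\omega\in L^1$, \eqref{FGR} and \eqref{kappa}. For $\beta\le0$ the only bounded solution is $b=\beta=0$. Thus $b,\beta\to0$, and $U\to Q$ in $L^2$.

It also follows that $\lambda(s')/\lambda(s)\to1$, uniformly for $|s-s'|\le M$, for each $M$. So both $t$ and $T^+-t$ are eventually at least $M\lambda^2/2$. This gives the claims about $\lambda(t)$.

\emph{The radiation.} Now that $Z$ is finite on $[0,\infty)$, Lemmas \ref{lgood} and \ref{lgram} hold with $S=\infty$, with the same proofs. In particular $h\in L^2Y^*$ and $\tilde G\in L^{p'}_{s,y}$. By \eqref{weq}, \eqref{free} and \eqref{var}, $X(s)$ is Cauchy in $L^2$ as $s\to\infty$. Call its limit $X_+$. Then
\begin{equation}\label{rad}
\|g(s)\sigma\eps(s)-e^{it\Delta}X_+\|_2\to0 .
\end{equation}

If $d=3$, take $u_+=X_+$. Since $D(s,0)\to\infty$, \eqref{Udecay} and a density argument show that $g(s)^{-1}e^{it\Delta}u_+\to0$ in $L^2_{loc}$. So $\eps(s)\to0$ in $L^2_{loc}$.

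If $d=1$, then $\eps(s)\to0$ in $L^2_{loc}$ by \eqref{local}. Hence \eqref{rad} gives
\[
\|g(s)\eps(s)-\operatorname{sgn}(x)e^{it\Delta}X_+\|_2\to0 .
\]
When $T^+<\infty$, take $u_+=e^{-iT^+\Delta}(\operatorname{sgn}(x)e^{iT^+\Delta}X_+)$. When $T^+=\infty$, take $\hat u_+(\xi)=\operatorname{sgn}(\xi)\hat X_+(\xi)$, and use the $L^2$ asymptotics
\[
e^{it\Delta}f=(2it)^{-1/2}e^{ix^2/4t}\hat f(x/2t)+o(1).
\]

In every case $\|g(s)\eps(s)-e^{it\Delta}u_+\|_2\to0$ and $U\to Q$, which gives the limit in \eqref{res}. Since $\eps$ is bounded in $L^2$ and tends to zero in $L^2_{loc}$, $g^{-1}u=U+\eps\to Q$ weakly in $L^2$ and strongly in $L^2_{loc}$. Finally,
\[
\|u_0\|_2^2=\lim_{s\to\infty}\|U+\eps\|_2^2=\|Q\|_2^2+\|u_+\|_2^2 .
\]
This proves Theorem \ref{tcond}, and with it Theorems \ref{t1} and \ref{t3}. $\Box$

\begin{thebibliography}{99}

\bibitem{B} M. Beceanu. New estimates for a time-dependent Schr\"odinger equation. \emph{Duke Math. J.}, 159:417--477, 2011.

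\bibitem{CW} T. Cazenave and F. B. Weissler. The Cauchy problem for the critical nonlinear Schr\"odinger equation in $H^s$. \emph{Nonlinear Anal.}, 14:807--836, 1990.

\bibitem{CK} M. Christ and A. Kiselev. Maximal functions associated to filtrations. \emph{J. Funct. Anal.}, 179:409--425, 2001.

\bibitem{D15} B. Dodson. Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state. \emph{Adv. Math.}, 285:1589--1618, 2015.

\bibitem{Dseq1} B. Dodson. The $L^2$ sequential convergence of a solution to the one dimensional, mass-critical NLS above the ground state. arXiv:2011.02569.

\bibitem{Dseqd} B. Dodson. The $L^2$ sequential convergence of a solution to the mass-critical NLS above the ground state. arXiv:2101.09172.

\bibitem{D1} B. Dodson. A determination of the blowup solutions to the focusing, quintic NLS with mass equal to the mass of the soliton. \emph{Anal. PDE}, 17, 2024. arXiv:2104.11690.

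\bibitem{Dd} B. Dodson. A determination of the blowup solutions to the focusing NLS with mass equal to the mass of the soliton. \emph{Ann. PDE}, 9, 2023. arXiv:2106.02723.

\bibitem{ES} M. B. Erdo\u gan and W. Schlag. Dispersive estimates for Schr\"odinger operators in the presence of a resonance and/or an eigenvalue at zero energy in dimension three: II. \emph{J. Anal. Math.}, 99:199--248, 2006. Numbering as in arXiv:math/0504585.

\bibitem{Fan} C. Fan. The $L^2$ weak sequential convergence of radial focusing mass critical NLS solutions with mass above the ground state. \emph{Int. Math. Res. Not.}, (7):4864--4906, 2021.

\bibitem{FMR} G. Fibich, F. Merle, and P. Rapha\"el. Proof of a spectral property related to the singularity formation for the $L^2$ critical nonlinear Schr\"odinger equation. \emph{Physica D}, 220:1--13, 2006.

\bibitem{HHK} M. Hadac, S. Herr, and H. Koch. Well-posedness and scattering for the KP-II equation in a critical space. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:917--941, 2009.

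\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega. Small solutions to nonlinear Schr\"odinger equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 10:255--288, 1993.

\bibitem{KS} J. Krieger and W. Schlag. Non-generic blow-up solutions for the critical focusing NLS in 1-D. \emph{J. Eur. Math. Soc.}, 11:1--125, 2009. Numbering as in arXiv:math/0508576.

\bibitem{KK} B. Kwak and S. Kwon. A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation. arXiv:2602.21968.

\bibitem{MS} J. L. Marzuola and G. Simpson. Spectral analysis for matrix Hamiltonian operators. \emph{Nonlinearity}, 24:389--429, 2011.

\bibitem{MD} Mass decomposition at finite-time blow-up for the focusing mass-critical nonlinear Schr\"odinger equation. Preprint, arXiv:2612.14629.

\bibitem{MR1} F. Merle and P. Rapha\"el. The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation. \emph{Ann. of Math.}, 161:157--222, 2005.

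\bibitem{MR2} F. Merle and P. Rapha\"el. On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation. \emph{Invent. Math.}, 156:565--672, 2004.

\bibitem{MR3} F. Merle and P. Rapha\"el. On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation. \emph{J. Amer. Math. Soc.}, 19:37--90, 2006.

\bibitem{MR4} F. Merle and P. Rapha\"el. Profiles and quantization of the blow up mass for critical nonlinear Schr\"odinger equation. \emph{Comm. Math. Phys.}, 253:675--704, 2005.

\bibitem{P} G. Perelman. On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation. \emph{Ann. Henri Poincar\'e}, 2:605--673, 2001.

\bibitem{SW} A. Soffer and M. I. Weinstein. Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations. \emph{Invent. Math.}, 136:9--74, 1999.

\bibitem{TVZ} T. Tao, M. Visan, and X. Zhang. Minimal-mass blowup solutions of the mass-critical NLS. \emph{Forum Math.}, 20:881--919, 2008.

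\bibitem{W} M. I. Weinstein. Modulational stability of ground states of nonlinear Schr\"odinger equations. \emph{SIAM J. Math. Anal.}, 16:472--491, 1985.

\bibitem{YRZ} K. Yang, S. Roudenko, and Y. Zhao. Blow-up dynamics and spectral property in the $L^2$-critical nonlinear Schr\"odinger equation in high dimensions. \emph{Nonlinearity}, 31:4354--4392, 2018.

\end{thebibliography}
\end{document}
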